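\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Anderson localization for alloy-type random magnetic fields.}

\vskip 7mm
{\bf Abstract:}
\end{center}

We consider a quantum particle in $\R^d$, $d\geq2$, whose only source of disorder is a magnetic field. The field is a sum of translates of one compactly supported profile, with independent amplitudes drawn from a compactly supported H\"older continuous law. When zero belongs to the support of this law, we prove Anderson and dynamical localization at the bottom of the spectrum, for every profile and every strength of the disorder. In two dimensions, with a constant background field and a non-negative profile, we prove the same at edges of the Landau bands. Earlier results in the continuum needed a stationary vector potential, or randomness on arbitrarily short scales. The proof uses gauge invariant magnetic perturbation theory with complex fluxes, and it requires no monotonicity.

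\medskip
\noindent MSC-2020 number: 82B44, 47B80, 81Q10, 35J10.

\medskip
\noindent Keywords: Random Schr\"odinger operators, random magnetic fields, Anderson localization, magnetic perturbation theory, multiscale analysis.

\section{Introduction and main results}

\subsection{Introduction}
This paper addresses the question whether a random magnetic field, acting alone, localizes a charged particle. We treat the magnetic counterpart of the continuum Anderson model: each site of $\Z^d$ carries a copy of a fixed field profile, multiplied by an independent random amplitude. For electric disorder, proofs of localization rest on a Wegner estimate, which is usually obtained from the monotonicity of the eigenvalues in the amplitudes. Magnetic disorder has no such monotonicity. It is also non-local: in the plane, a profile with non-zero flux has no vector potential decaying faster than $|x|^{-1}$.

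Lifshitz tails for random magnetic fields go back to Ueki \cite{U1} and Nakamura \cite{Na}, but localization has been obtained only for special models. Klopp, Nakamura, Nakano and Nomura \cite{KNNN} treated a lattice model in which neighboring random fluxes cancel. The works \cite{HK,GHK,U2} deal with stationary random vector potentials, under additional hypotheses on the coupling or on the scalar part of the operator. The closest results to ours are those of Erd\H{o}s and Hasler \cite{EH1,EH2}, who proved a Wegner estimate and localization at band edges for stationary fields in the plane. Their field must have a positive lower bound and must contain independent fluctuations on arbitrarily short length scales, which rules out the alloy-type model. Their method was adapted to certain Gaussian fields in \cite{U3}, and to lattice fluxes staying away from $0$ and $\pi$ in \cite{EH3}. To our knowledge, localization for the alloy-type field has remained open, both at the bottom of the spectrum without background field and, for profiles with non-zero flux, at the edges of the Landau bands.

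Here we prove localization in both situations. The main tool is the gauge invariant magnetic perturbation theory of Cornean and Nenciu \cite{CN,Ne}, in the form applied by Briet and Savoie \cite[Sect.~3]{BS} to the magnetic response of disordered systems. Its principle is that an unperturbed resolvent, multiplied by a magnetic phase, inverts the perturbed operator up to an error involving only the perturbing \emph{field}. We apply this principle to local inverses and to \emph{complex} amplitudes. The long-range perturbation is thereby reduced to a holomorphic matrix of controlled size, on a polydisc of fixed radius. We can then follow an idea of Bourgain \cite{Bo} (see also \cite{BGS}), who showed for lattice models with on-site disorder that analyticity, together with one non-resonant configuration, can replace monotonicity in a multiscale analysis.

\subsection{The setting and the main results}
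Let $d\geq2$. Distances and Lipschitz constants refer to the maximum norm $|\cdot|$ of $\R^d$. We put $\Lambda_L(x):=\{y:|y-x|<L\}$, and $\chi_x$ is the indicator function of $\Lambda_{1/2}(x)$. The norm of $L^2(U)$ is written $\|\cdot\|_U$, without subscript if $U=\R^d$.

A \emph{magnetic field} is a closed real $2$-form $B$ with components $B_{ik}\in C^1(\R^d)$. If $d=2$ we identify it with the function $B_{12}$. The following hypotheses are in force throughout.
\begin{itemize}
\item[(P)] $B_0$ is a $\Z^d$-periodic magnetic field, and $V\in L^\infty(\R^d;\R)$ is $\Z^d$-periodic.
\item[(R1)] $u$ is a magnetic field, not identically zero, supported in some cube $\Lambda_{r_0}(0)$.
\item[(R2)] The amplitudes $\omega=(\omega_j)_{j\in\Z^d}\in\Omega:=[-1,1]^{\Z^d}$ are independent with common law $\nu$. There are $c_\nu,\theta>0$ such that $\nu(J)\leq c_\nu|J|^\theta$ for every interval $J$.
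\end{itemize}
The random field and its vector potential are:
\begin{equation}\label{field}
B_\omega(x):=B_0(x)+\sum_{j\in\Z^d}\omega_j\,u(x-j),\qquad
A_{\omega,k}(x):=\sum_{i=1}^d x_i\int_0^1 t\,B_{\omega,ik}(tx)\,\mathrm{d}t .
\end{equation}
Since $A_\omega$ is $C^1$, the operator
\begin{equation*}
H_\omega:=\pi_\omega^2+V,\qquad \pi_\omega:=-i\nabla-A_\omega,
\end{equation*}
is essentially self-adjoint on $C_0^\infty(\R^d)$, see \cite[Chap.~1]{CFKS}, and its domain lies in $H^2_{\mathrm{loc}}(\R^d)$. The map $\omega\mapsto H_\omega$ is continuous in the strong resolvent sense. As recalled in Section 2.1, the spectrum of $H_\omega$ is almost surely equal to:
\begin{equation}\label{Sigma}
\Sigma:=\overline{\textstyle\bigcup\big\{\sigma(H_\omega):\omega\in(\supp\nu)^{\Z^d}\big\}}.
\end{equation}

We say that $H_\omega$ is \emph{localized} in a bounded interval $I$ if there are non-random constants $c,C,\zeta>0$ such that:
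\begin{itemize}
\item[(L1)] Almost surely, the spectrum of $H_\omega$ in $I$ is pure point, and each eigenfunction $\psi$ with eigenvalue in $I$ satisfies $\|\chi_x\psi\|\leq C_\psi\e^{-c|x|}$ for some $C_\psi<\infty$.
\item[(L2)] For all $x,y\in\Z^d$,
\begin{equation*}
\mathbb{E}\Big[\sup_{t\in\R}\big\|\chi_x\,\e^{-itH_\omega}\one_I(H_\omega)\,\chi_y\big\|\Big]\leq C\e^{-|x-y|^\zeta}.
\end{equation*}
\end{itemize}

Our first result concerns the model without background field.

\begin{theorem}\label{thm1}
Suppose that $B_0=0$ and $0\in\supp\nu$. Let $E_0:=\inf\sigma(-\Delta+V)$. Then:\\
i) $E_0=\inf\Sigma$, and $E_0$ is an accumulation point of $\Sigma$.\\
ii) $H_\omega$ is localized in a neighborhood of $E_0$.
\end{theorem}

The second one concerns the Landau Hamiltonian.

\begin{theorem}\label{thm2}
Suppose that $d=2$, $V=0$, $B_0>0$ is constant, $u\geq0$ and $\supp\nu\subset[0,1]$. Put $B_-:=B_0$ and $B_+:=B_0+\max_x\sum_ju(x-j)$. Then:
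\begin{equation}\label{bands}
\Sigma\subset\bigcup_{n\geq0}\big[(2n+1)B_-,(2n+1)B_+\big].
\end{equation}
Moreover, $E_0$ is an accumulation point of $\Sigma$ and $H_\omega$ is localized in a neighborhood of $E_0$, in each of the following cases, where $n\geq 0$ is an integer:\\
i) $E_0=(2n+1)B_-$, provided that $0\in\supp\nu$ and $(2n-1)B_+<(2n+1)B_-$.\\
ii) $E_0=(2n+1)B_+$, provided that $1\in\supp\nu$, $\sum_ju(\cdot-j)$ is constant and $(2n+1)B_+<(2n+3)B_-$.
\end{theorem}

Both theorems come from a finite-volume criterion. For a cube $\Lambda$, let $\mathcal{D}(\Lambda)$ be the space of $H^2$-functions with compact support in $\Lambda$, and define:
\begin{equation*}
\delta_\Lambda(\omega,E):=\inf\big\{\|(H_\omega-E)\psi\|:\psi\in\mathcal{D}(\Lambda),\ \|\psi\|=1\big\}.
\end{equation*}
This is a $1$-Lipschitz function of $E$. We fix the exponents:
\begin{equation}\label{exponents}
\alpha:=17(2d+3)(4d+3),\qquad p:=2d\alpha+1 .
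\end{equation}

\begin{theorem}\label{thm3}
For every $E_*>0$ there is a length $L_*$, depending only on $d,B_0,V,u,c_\nu,\theta$ and $E_*$, with the following property. Let $|E_0|\leq E_*$, and suppose that for one even integer $L_0\geq L_*$:
\begin{equation}\label{initial}
\PP\big(\delta_{\Lambda_{L_0}(0)}(\omega,E_0)<L_0^{-1/4}\big)\leq L_0^{-p}.
\end{equation}
Then $H_\omega$ is localized in $I:=\{E:|E-E_0|\leq\frac14L_0^{-1/4}\}$, and $I$ contains no isolated point of $\Sigma$.
\end{theorem}

\subsection{Discussions and examples}
Hypothesis (R1) restricts neither the size, nor the sign, nor the flux of $u$. Hypothesis (R2) allows all bounded densities as well as some singular continuous laws. Here are three examples.

\smallskip
\noindent\textbf{1.} \textit{Fields with zero mean.} Take $B_0=0$, $V=0$, any profile $u$, and $\omega_j$ uniform on $[-1,1]$. By Theorem \ref{thm1}, the operator $(-i\nabla-A_\omega)^2$ is localized at low energy in every dimension $d\geq2$.

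\smallskip
\noindent\textbf{2.} \textit{Broadened Landau levels.} In Theorem \ref{thm2}, let $\sum_ju(\cdot-j)$ be constant and $\omega_j$ uniform on $[0,1]$. Constant configurations show that \eqref{bands} is an equality. The theorem then gives localization at the bottom of $\Sigma$ and at both edges of \emph{every} gap of $\Sigma$. For $n=0$ the inequality in case $i)$ always holds, so the bottom of the spectrum is covered for any strength of the disorder.

\smallskip
\noindent\textbf{3.} \textit{Dilute magnetic impurities.} Let $B_0,V,u$ be arbitrary and $\nu=(1-\varepsilon)\nu_0+\varepsilon\nu_1$, where $\nu_0,\nu_1$ satisfy (R2). Let $J$ be a compact interval disjoint from the almost sure spectrum $\Sigma_0$ associated with $\nu_0$. For integers $L\geq r_0$, all the amplitudes affecting the field in $\Lambda_L(0)$ lie in $\supp\nu_0$ with probability at least $1-\varepsilon(4L)^d$. In that case $\delta_{\Lambda_L(0)}(\omega,E)\geq\dist(J,\Sigma_0)$ for $E\in J$. Since $L_*$ does not depend on $\varepsilon$, Theorem \ref{thm3} shows that for small $\varepsilon$ all the spectrum created in $J$ by the impurities is localized.

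\smallskip
The method has limits. It does not cover laws with atoms. Our Wegner-type bound (Proposition \ref{wegner}) is obtained only in the localized region, whereas that of \cite{EH1} holds at all energies for the model considered there. Finally, for a general periodic background field we do not know whether \eqref{initial} holds at $\inf\Sigma$.

\subsection{The content}
Section 2 introduces a gauge invariant notion of good cube, free of boundary conditions, and contains the deterministic step of the multiscale analysis. Section 3 is the core of the paper: magnetic perturbation theory with complex fluxes is used there to show that resonances are unlikely. Section 4 carries out the induction on scales, along the lines of \cite{FS,DK}. The three theorems are proved in Section 5. Two auxiliary lemmas are proved in the appendix, Section 6.

In Sections 2--4 all energies satisfy $|E|\leq E_*+1$. The constants $c,C>0$, and the meaning of ``large'', depend there only on the data listed in Theorem \ref{thm3}.

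\section{Gauge invariant finite-volume estimates}

\subsection{The magnetic phase}
Let $A$ be a $C^1$ vector potential, possibly complex, with field $B_{ik}=\partial_iA_k-\partial_kA_i$. Its magnetic phase is:
\begin{equation*}
\phi_A(y,x):=\int_0^1A\big(x+t(y-x)\big)\cdot(y-x)\,\mathrm{d}t .
\end{equation*}
Differentiation under the integral gives:
\begin{equation}\label{phase}
A_k(y)-\partial_{y_k}\phi_A(y,x)=\sum_{i=1}^d(y_i-x_i)\int_0^1t\,B_{ik}\big(x+t(y-x)\big)\,\mathrm{d}t .
\end{equation}
In particular, if $B$ vanishes on a convex open set containing $x$, then $\phi_A(\cdot,x)$ is a $C^2$ primitive of $A$ on this set. There, for any other $C^1$ potential $A'$:
\begin{equation}\label{gauge}
(-i\nabla-A'-A)^2=\e^{i\phi_A(\cdot,x)}(-i\nabla-A')^2\,\e^{-i\phi_A(\cdot,x)} .
\end{equation}

Let $L\geq r_0$. By \eqref{gauge}, the action of $H_\omega$ in $\Lambda_L(x)$ is determined, up to a unitary gauge transformation, by the amplitudes with indices in
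\begin{equation*}
D_L(x):=\Z^d\cap\Lambda_{2L}(x).
\end{equation*}
Therefore gauge invariant quantities attached to $\Lambda_L(x)$ and $\Lambda_L(y)$ are independent when $|x-y|\geq4L$. Examples are $\delta_\Lambda$ and the Dirichlet eigenvalues. By \eqref{gauge} and periodicity, their law does not depend on the center $x\in\Z^d$.

This also justifies \eqref{Sigma}. A spectral point of $H_{\omega'}$, $\omega'\in(\supp\nu)^{\Z^d}$, has a Weyl sequence in $C_0^\infty(\R^d)$. Almost surely, every finite pattern with values in $\supp\nu$ is approximated arbitrarily well by translates of $\omega$. Translating the Weyl sequence and changing the gauge gives $\Sigma\subset\sigma(H_\omega)$. The other inclusion holds almost surely by definition.

We shall often use the following commutator bound. Let $\chi$ be a smooth cutoff whose first and second derivatives are bounded by $C$, and let $U$ be the $1$-neighborhood of $\supp\nabla\chi$. For every $1$-Lipschitz real function $w$ and every $\psi$ which is $H^2$ on $U$:
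\begin{equation}\label{comm}
\big\|\e^w[H_\omega,\chi]\psi\big\|\leq C\big(\|\e^w\psi\|_U+\|\e^w(H_\omega-E)\psi\|_U\big).
\end{equation}
Indeed, $[H_\omega,\chi]=-2i\nabla\chi\cdot\pi_\omega-\Delta\chi$. Testing $(H_\omega-E)\psi$ against $\eta^2\psi$, with a cutoff $\eta$, bounds $\|\pi_\omega\psi\|_{\Lambda_{1/4}(y)}$ by $C(\|\psi\|_{\Lambda_{1/2}(y)}+\|(H_\omega-E)\psi\|_{\Lambda_{1/2}(y)})$. One then sums over a covering of $\supp\nabla\chi$.

\subsection{Good cubes}

\begin{definition}\label{good}
Let $0\leq m\leq1$. The cube $\Lambda_L(x)$ is \emph{$(m,E)$-good} for $\omega$ if
\begin{equation*}
\|\e^w\psi\|\leq\e^{\sqrt L}\,\|\e^w(H_\omega-E)\psi\|
\end{equation*}
for all $\psi\in\mathcal{D}(\Lambda_L(x))$ and all $m$-Lipschitz functions $w:\R^d\to\R$. Otherwise it is \emph{$(m,E)$-bad}.
\end{definition}

This property is gauge invariant. The set of $(\omega,E)$ for which it holds is closed, and $\delta_\Lambda$ is upper semicontinuous. Since $\Omega$ is compact, all the events used below are measurable.

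The \emph{cell} of $\Lambda_\ell(x)$ is $C_\ell(x):=x+[-\ell/4,\ell/4)^d$.

\begin{lemma}\label{local}
Let $\ell$ be large, let $\Lambda_\ell(x)$ be $(m,E)$-good, and let $w$ be $m'$-Lipschitz with $0\leq m'\leq m$. Then for all $\psi\in H^2(\Lambda_\ell(x))$:
\begin{equation}\label{localest}
\|\e^w\psi\|_{C_\ell(x)}\leq C\e^{\sqrt\ell}\Big(\|\e^w(H_\omega-E)\psi\|_{\Lambda_\ell(x)}+\e^{-(m-m')\ell/2}\|\e^w\psi\|_{\Lambda_\ell(x)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi=1$ on $\Lambda_{\ell-3}(x)$, supported in $\Lambda_{\ell-2}(x)$. Apply Definition \ref{good} to $\chi\psi$ with the weight $w-(m-m')\dist(\cdot,C_\ell(x))$. On $\supp\nabla\chi$ this distance is at least $\ell/2$, and \eqref{comm} gives the result.
\end{proof}

Until the end of Section 4.1, $\ell$ is a large even integer, $L:=\ell^\alpha$, and $\Lambda:=\Lambda_L(x_0)$ with $x_0\in\Z^d$. We set:
\begin{equation*}
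\mathcal{G}:=\big\{x\in\tfrac\ell2\Z^d:\ C_\ell(x)\cap\Lambda\neq\emptyset\big\},\qquad\#\mathcal{G}\leq L^d .
\end{equation*}
The cells $C_\ell(x)$, $x\in\mathcal{G}$, are disjoint and cover $\Lambda$. Each point of $\R^d$ belongs to at most $4^d$ of the cubes $\Lambda_\ell(x)$, $x\in\mathcal{G}$. A point $x\in\mathcal{G}$ is called good or bad according to $\Lambda_\ell(x)$.

\begin{proposition}\label{step}
Let $5\ell^{-1/2}\leq m\leq1$. Suppose that at most $\ell^2$ points of $\mathcal{G}$ are $(m,E)$-bad, and that $\delta_\Lambda(\omega,E)\geq\e^{-L^{1/4}}$. Then $\Lambda$ is $(m-5\ell^{-1/2},E)$-good.
\end{proposition}

\begin{proof}
Put $\tau:=\ell^{-1/2}$. Let $\psi\in\mathcal{D}(\Lambda)$ and $f:=(H_\omega-E)\psi$, and let $Y$ be the union of the cells of the bad points. Sum the squares of \eqref{localest} over the good points, with $m'=m-4\tau$. The last term carries the factor $C\e^{-\sqrt\ell}$ and can be absorbed. Hence, for every $(m-4\tau)$-Lipschitz $v$:
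\begin{equation}\label{patch}
\|\e^v\psi\|\leq C\e^{\sqrt\ell}\|\e^vf\|+2\|\e^v\psi\|_Y .
\end{equation}
This proves the claim if $Y=\emptyset$, so we assume $Y\neq\emptyset$.

Let $w$ be $(m-5\tau)$-Lipschitz. We first flatten it near the bad points. Put $\rho:=L^{1/3}$ and $\rho':=6\ell^2\rho$. Let $Z\subset\R$ be the union of the intervals $[w(x)-\rho',w(x)+\rho']$ over the bad $x$, and define:
\begin{equation*}
\tilde w(y):=\int_0^{w(y)}\one_{\R\setminus Z}(t)\,\mathrm{d}t .
\end{equation*}
Then $\tilde w$ is $(m-5\tau)$-Lipschitz, it is constant on $\Lambda_{\rho'}(x)$ for each bad $x$, and $|\tilde w-w|\leq12\ell^4\rho$. Let $\mathcal{F}:=\{y:\dist(y,Y)\geq\rho\}$. Taking $v=\tilde w+\tau\min\{\dist(\cdot,Y),\rho\}$ in \eqref{patch}, we get:
\begin{equation}\label{far}
\|\e^{\tilde w}\psi\|_{\mathcal{F}}\leq C\e^{\sqrt\ell}\|\e^{\tilde w}f\|+2\e^{-\tau\rho}\|\e^{\tilde w}\psi\|_Y .
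\end{equation}

Fix a bad point $x$. Among the radii $r=5\rho i$, $1\leq i\leq\ell^2+1$, there is one such that $\big||x'-x|-r\big|\geq2\rho$ for all bad $x'$. The shell $\{y:r-1\leq|y-x|\leq r+2\}$ is then contained in $\mathcal{F}\cap\Lambda_{\rho'}(x)$. Take $\chi=1$ on $\Lambda_r(x)$, supported in $\Lambda_{r+1}(x)$. Since $\chi\psi\in\mathcal{D}(\Lambda)$, the assumption on $\delta_\Lambda$ and \eqref{comm} give:
\begin{equation*}
\|\psi\|_{C_\ell(x)}\leq C\e^{L^{1/4}}\big(\|f\|_{\Lambda_{\rho'}(x)}+\|\psi\|_{\mathcal{F}\cap\Lambda_{\rho'}(x)}\big).
\end{equation*}
Multiply by the constant value of $\e^{\tilde w}$ on $\Lambda_{\rho'}(x)$, and sum over the bad points:
\begin{equation}\label{near}
\|\e^{\tilde w}\psi\|_Y\leq C\ell^2\e^{L^{1/4}}\big(\|\e^{\tilde w}f\|+\|\e^{\tilde w}\psi\|_{\mathcal{F}}\big).
\end{equation}

We have $\tau\rho\geq2L^{1/4}$. So we can insert \eqref{far} in \eqref{near} and absorb the last term. Using \eqref{patch} with $v=\tilde w$, and returning to $w$, we obtain:
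\begin{equation*}
\|\e^w\psi\|\leq C\ell^2\exp\big(L^{1/4}+\sqrt\ell+24\ell^4L^{1/3}\big)\|\e^wf\| .
\end{equation*}
Since $\alpha>24$, the constant is at most $\e^{\sqrt L}$ for large $\ell$.
\end{proof}

\section{A non-resonance estimate through complex fluxes}

In view of Proposition \ref{step}, we need a lower bound on $\delta_\Lambda$. We show that it is very likely to hold when a configuration without bad points is resampled on a small set of sites. Put:
\begin{equation*}
s:=\ell^{4d+3}.
\end{equation*}

\begin{proposition}\label{main}
Let $4\ell^{-1/2}\leq m\leq1$, and let $\omega^*\in\Omega$ be a configuration for which all points of $\mathcal{G}$ are $(m,E)$-good. Let $S\subset\Z^d$ with $\#S\leq s$. Let $\omega_j=\omega_j^*$ for $j\notin S$, and let the $\omega_j$, $j\in S$, be independent with law $\nu$. Then:
\begin{equation*}
\nu^{\otimes S}\big(\delta_\Lambda(\omega,E)<2\e^{-L^{1/4}}\big)\leq\e^{-s}.
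\end{equation*}
\end{proposition}

\subsection{Some preliminary results}
The first ingredient is a Cartan-type estimate for product measures. Its proof is in Section 6.1.

\begin{lemma}\label{cartan}
Let $M$ be a large integer and $k\leq M$. Let $F$ be holomorphic on $\{z\in\mathbb{C}^k:\max_j|z_j|<30\}$, with $|F|\leq1$ and $|F(0)|\geq\e^{-M}$. Let $z_1,\dots,z_k$ be independent random variables in $[-2,2]$ whose laws obey the H\"older bound of (R2). Then $\PP(|F(z)|\leq\e^{-M^4})\leq\e^{-M}$.
\end{lemma}

We now continue the Hamiltonian to complex amplitudes, under the assumptions of Proposition \ref{main}. Let $a$ be the vector potential of $u$ given by the formula in \eqref{field}. Since $u$ has compact support:
\begin{equation}\label{tail}
|a(x)|\leq C(1+|x|)^{-1},\qquad|\nabla a(x)|\leq C .
\end{equation}
Write $H_*:=H_{\omega^*}$ and $\pi_*:=\pi_{\omega^*}$. For $z$ in the polydisc $\mathcal{P}:=\{z\in\mathbb{C}^S:\max_j|z_j|<30\}$, define on the domain of $H_*$:
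\begin{equation*}
a_z:=\sum_{j\in S}z_j\,a(\cdot-j),\qquad
H(z):=(\pi_*-a_z)^2+V=H_*-2a_z\cdot\pi_*+i\operatorname{div}a_z+a_z\cdot a_z .
\end{equation*}
For $z=(\omega_j-\omega_j^*)_{j\in S}\in[-2,2]^S$, the operators $H(z)$ and $H_\omega$ have the same field, so they are gauge equivalent.

We have $|a_z|+|\operatorname{div}a_z|\leq Cs$. Choose $\kappa:=C_1s^2$, with a constant $C_1$ so large that $\|(H(z)-H_*)(H_*-E+\kappa)^{-1}\|\leq\frac12$ on $\mathcal{P}$. Then $Q(z):=(H(z)-E+\kappa)^{-1}$ is holomorphic on $\mathcal{P}$, and:
\begin{equation}\label{Q}
\|Q(z)\|\leq C\kappa^{-1},\qquad\|\pi_*Q(z)\|\leq C\kappa^{-1/2}.
\end{equation}

At the energy $E$ itself, such a Neumann series is useless. The available inverses may have norm $\e^{\sqrt\ell}$, while the tail \eqref{tail} is only polynomially small in $\ell$ throughout $\Lambda$. In the next lemma this tail is absorbed into the magnetic phase.

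\begin{lemma}\label{parametrix}
There are an orthogonal projection $\Pi$ in $L^2(\R^d)$ of rank $n\leq s^{2d+2}$, and bounded operators $G(z),R(z)$ depending holomorphically on $z\in\mathcal{P}$, such that $\|G(z)\|\leq C\e^{\sqrt\ell}$, $\|R(z)\|\leq\frac12$, and:
\begin{equation}\label{paramid}
\big(1-R(z)\big)\psi=\Pi\psi+G(z)\big(H(z)-E\big)\psi,\qquad\psi\in\mathcal{D}(\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\mathcal{G}$. By Lemma \ref{local} with $w=0$ and $m'=0$, the linear map
\begin{equation*}
\big(\e^{\sqrt\ell}(H_*-E)\psi,\ \e^{-\sqrt\ell}\psi\big)\longmapsto\one_{C_\ell(x)}\psi,\qquad\psi\in H^2(\Lambda_\ell(x)),
\end{equation*}
has norm at most $C$ on a subspace of $L^2(\Lambda_\ell(x))\oplus L^2(\Lambda_\ell(x))$. Extend it to the whole space with the same norm. This yields operators $G_x,R_x:L^2(\Lambda_\ell(x))\to L^2(C_\ell(x))$ such that:
\begin{equation}\label{leftinv}
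\one_{C_\ell(x)}\psi=G_x(H_*-E)\psi+R_x\psi,\qquad\|G_x\|\leq C\e^{\sqrt\ell},\quad\|R_x\|\leq C\e^{-\sqrt\ell}.
\end{equation}

Call $x$ \emph{far} if $\dist(x,S)\geq2s\ell$. In that case the field of $a_z$ vanishes on $\Lambda_\ell(x)$, and $|a_z|\leq C/\ell$ there by \eqref{tail}. The phase $\phi_{z,x}:=\phi_{a_z}(\cdot,x)$ is linear in $z$ and satisfies $|\phi_{z,x}|\leq C$ on $\Lambda_\ell(x)$, for all $z\in\mathcal{P}$. Define:
\begin{equation*}
\tilde G_x(z):=\e^{i\phi_{z,x}}G_x\,\e^{-i\phi_{z,x}},\qquad\tilde R_x(z):=\e^{i\phi_{z,x}}R_x\,\e^{-i\phi_{z,x}} .
\end{equation*}
These operators are holomorphic in $z$ and obey the bounds in \eqref{leftinv} with a larger $C$. Applying \eqref{leftinv} to $\e^{-i\phi_{z,x}}\psi$ and using \eqref{gauge}, we find:
\begin{equation}\label{twisted}
\one_{C_\ell(x)}\psi=\tilde G_x(z)\big(H(z)-E\big)\psi+\tilde R_x(z)\psi .
\end{equation}

Let $\mathcal{N}$ be the union of the cells of the points of $\mathcal{G}$ which are not far. Its volume is at most $s(5s\ell)^d$. Tile it by cubes $q$ of side $h$, where $1/h$ is an integer, and call $x_q$ their centers. Let $\Pi$ project onto the span of the functions $\one_q\exp(i\phi_{A_{\omega^*}}(\cdot,x_q))$. The field $B_{\omega^*}$ is bounded, so \eqref{phase} gives $|A_{\omega^*}-\nabla\phi_{A_{\omega^*}}(\cdot,x_q)|\leq Ch$ on $q$. By the Poincar\'e inequality on each $q$, for $f$ in the form domain of $H_*$:
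\begin{equation*}
\|(\one_{\mathcal{N}}-\Pi)f\|\leq Ch\big(\|\pi_*f\|+\|f\|\big).
\end{equation*}
In view of \eqref{Q}, we can choose $1/h\leq Cs$ so that $\|\kappa(\one_{\mathcal{N}}-\Pi)Q(z)\|\leq\frac14$ on $\mathcal{P}$. Then $n\leq Cs^{2d+1}\ell^d\leq s^{2d+2}$. Finally set:
\begin{align*}
G(z)&:=\sum_{x\ \mathrm{far}}\tilde G_x(z)\one_{\Lambda_\ell(x)}+(\one_{\mathcal{N}}-\Pi)Q(z),\\
R(z)&:=\sum_{x\ \mathrm{far}}\tilde R_x(z)\one_{\Lambda_\ell(x)}+\kappa(\one_{\mathcal{N}}-\Pi)Q(z).
\end{align*}
The cells are disjoint and the cubes have bounded overlap, which gives the norm bounds. The identity \eqref{paramid} follows from \eqref{twisted} and from $\psi=Q(z)(H(z)-E)\psi+\kappa Q(z)\psi$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Define $T(z):L^2(\R^d)\to L^2(\R^d)\oplus L^2(\R^d)$, and a map $\mathcal{M}(z)$ on the $n$-dimensional space $\Ran\Pi$, by:
\begin{equation*}
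T(z)f:=\big(f-\kappa Q(z)f,\ \one_{\R^d\setminus\Lambda}f\big),\qquad
\mathcal{M}(z):=T(z)\big(1-R(z)\big)^{-1}\big|_{\Ran\Pi}.
\end{equation*}
Both are holomorphic on $\mathcal{P}$, with norms bounded by a constant $C_2\geq1$.

\smallskip
\noindent\textit{Step 1: a resonance makes $\mathcal{M}(z)$ almost singular.} Let $z=(\omega_j-\omega^*_j)_{j\in S}$, and suppose that $\delta_\Lambda(\omega,E)<\eta:=2\e^{-L^{1/4}}$. There is a unit vector $\psi\in\mathcal{D}(\Lambda)$ such that $f:=(H(z)-E)\psi$ has norm less than $\eta$. By \eqref{paramid}:
\begin{equation*}
\|\Pi\psi\|\geq\tfrac12-C\e^{\sqrt\ell}\eta\geq\tfrac14 .
\end{equation*}
This is impossible if $\Pi=0$, so from now on we may assume $n\geq1$. Since $T(z)\psi=(Q(z)f,0)$, another use of \eqref{paramid} gives:
\begin{equation}\label{small}
\|\mathcal{M}(z)\Pi\psi\|=\big\|T(z)\psi-T(z)(1-R(z))^{-1}G(z)f\big\|\leq C\e^{\sqrt\ell}\eta\,\|\Pi\psi\| .
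\end{equation}

\smallskip
\noindent\textit{Step 2: $\mathcal{M}(0)$ is bounded from below.} Let $f\in L^2(\R^d)$, $\vartheta:=\|T(0)f\|$ and $g:=\kappa Q(0)f$. Then:
\begin{equation*}
\|f-g\|\leq\vartheta,\qquad\|g\|_{\R^d\setminus\Lambda}\leq2\vartheta,\qquad(H_*-E)g=\kappa(f-g).
\end{equation*}
Summing \eqref{leftinv} over all $x\in\mathcal{G}$, we get $\|g\|_\Lambda\leq C\e^{\sqrt\ell}\kappa\vartheta+C\e^{-\sqrt\ell}\|g\|$. Hence $\|f\|\leq C\kappa\e^{\sqrt\ell}\|T(0)f\|$. Now $\|1-R(0)\|\leq\frac32$, and $\kappa$ grows polynomially in $\ell$. Therefore:
\begin{equation}\label{large}
\|\mathcal{M}(0)\xi\|\geq\e^{-2\sqrt\ell}\|\xi\|,\qquad\xi\in\Ran\Pi .
\end{equation}

\smallskip
\noindent\textit{Step 3: conclusion.} Let $\mathcal{U}:\Ran\Pi\to L^2\oplus L^2$ be an isometry with the same range as $\mathcal{M}(0)$, and put:
\begin{equation*}
F(z):=\det\big(C_2^{-1}\,\mathcal{U}^*\mathcal{M}(z)\big),\qquad M:=s^{2d+3}.
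\end{equation*}
The function $F$ is holomorphic on $\mathcal{P}$. All singular values of the matrix inside the determinant are at most $1$, so $|F|$ is bounded by the smallest of them, and in particular by $1$. By \eqref{large}, $|F(0)|\geq\e^{-3n\sqrt\ell}\geq\e^{-M}$.

By \eqref{exponents}, $L^{1/4}=M^{17/4}$. Thus \eqref{small} shows that $\delta_\Lambda(\omega,E)<\eta$ implies
\begin{equation*}
|F(z)|\leq C\e^{\sqrt\ell}\eta\leq\e^{-M^4}.
\end{equation*}
By Lemma \ref{cartan}, this has probability at most $\e^{-M}\leq\e^{-s}$. \qed

\section{The multiscale analysis}

\subsection{A Wegner-type estimate}
To apply Proposition \ref{main}, we show that a typical configuration can be freed of its bad points by changing at most $s$ amplitudes.

\begin{proposition}\label{wegner}
Let $4\ell^{-1/2}\leq m\leq1$, and suppose that $\Lambda_\ell(0)$ is $(m,E)$-bad with probability at most $\ell^{-p}$. Then:\\
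i) The probability that more than $\ell^2$ points of $\mathcal{G}$ are $(m,E)$-bad is at most $\e^{-c\ell^2}$.\\
ii) $\PP\big(\delta_\Lambda(\omega,E)<2\e^{-L^{1/4}}\big)\leq\e^{-c\ell^2}$.
\end{proposition}

\begin{proof}
$i)$ At most $15^d$ points of $\mathcal{G}$ lie at distance less than $4\ell$ from a given one. So any set of more than $\ell^2$ points of $\mathcal{G}$ contains $2N$ points at mutual distances at least $4\ell$, where $N:=\lfloor\ell^2/(2\cdot15^d)\rfloor$. By independence, the probability in $i)$ is at most $(L^d\ell^{-p})^{2N}\leq\e^{-c\ell^2}$.

$ii)$ For a deterministic set $X\subset\mathcal{G}$ with $\#X\leq\ell^2$, and $i\geq1$, put:
\begin{equation*}
S_i(X):=\{j\in\Z^d:\dist(j,X)\leq4i\ell\}.
\end{equation*}
For $i\leq\ell^3$ we have $\#S_i(X)\leq\ell^2(8\ell^4+1)^d\leq s$. Say that $x\in\mathcal{G}$ \emph{touches} $S_i(X)$ if $D_\ell(x)\cap S_i(X)\neq\emptyset$. Let $\mathcal{A}_i(X)$ be the event that every $\omega'\in\Omega$ which agrees with $\omega$ outside $S_i(X)$ has a bad point touching $S_i(X)$.

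Taking $\omega'=\omega$, we see that $\PP(\mathcal{A}_i(X))\leq L^d\ell^{-p}\leq\e^{-1}$. Moreover $\mathcal{A}_i(X)$ depends only on the amplitudes in $S_{i+1}(X)\setminus S_i(X)$. For fixed $X$ these events are therefore independent, and:
\begin{equation}\label{repair}
\PP\Big(\bigcup_X\ \bigcap_{i\leq\ell^3}\mathcal{A}_i(X)\Big)\leq(L^d+1)^{\ell^2}\e^{-\ell^3}\leq\e^{-\ell^2}.
\end{equation}

For $S\subset\Z^d$, let $\mathcal{R}_S$ be the event that some $\omega^*\in\Omega$, equal to $\omega$ outside $S$, has no bad point in $\mathcal{G}$. Suppose that $\omega$ belongs neither to the event in $i)$ nor to the one in \eqref{repair}. Let $X$ be its set of bad points, and choose $i\leq\ell^3$ with $\omega\notin\mathcal{A}_i(X)$. A modification on $S_i(X)$ then makes all touching points good. The other points are not affected, and they were already good because every point of $X$ touches $S_i(X)$. Hence $\omega\in\mathcal{R}_{S_i(X)}$.

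The event $\mathcal{R}_S$ depends only on the amplitudes outside $S$. If $\#S\leq s$, Proposition \ref{main} and Fubini's theorem give:
\begin{equation*}
\PP\big(\mathcal{R}_S\cap\{\delta_\Lambda(\omega,E)<2\e^{-L^{1/4}}\}\big)\leq\e^{-s}.
\end{equation*}
There are at most $\ell^3(L^d+1)^{\ell^2}$ sets $S_i(X)$ with $i\leq\ell^3$. Summing over them proves $ii)$.
\end{proof}

\subsection{The induction on scales}
Assume \eqref{initial}. Let $I$ be as in Theorem \ref{thm3}, and let $I'$ be the interval with the same center and twice the length. Define:
\begin{equation*}
L_{k+1}:=L_k^\alpha,\qquad m_0:=L_0^{-1/3},\qquad m_{k+1}:=m_k-5L_k^{-1/2}.
\end{equation*}
For large $L_0$ we have $m_k\geq\bar m:=m_0/2$ for all $k$. Introduce:
\begin{align*}
p_k&:=\sup_{E\in I'}\PP\big(\Lambda_{L_k}(0)\text{ is $(m_k,E)$-bad}\big),\\
q_k&:=\sup_{\substack{x,y\in\Z^d\\|x-y|\geq4L_k}}\PP\big(\exists E\in I:\ \Lambda_{L_k}(x)\text{ and }\Lambda_{L_k}(y)\text{ are $(m_k,E)$-bad}\big).
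\end{align*}

\begin{proposition}\label{msa}
If $L_0$ is large, then $p_k\leq\e^{-L_{k-1}}$ and $q_k\leq\e^{-L_{k-1}}$ for all $k\geq1$.
\end{proposition}

\begin{proof}
We first show that $p_0,q_0\leq L_0^{-p}$, by a Combes--Thomas argument. Suppose that $\delta_{\Lambda_{L_0}(x)}(\omega,E_0)\geq L_0^{-1/4}$. Then $\delta_{\Lambda_{L_0}(x)}(\omega,E)\geq\frac12L_0^{-1/4}$ for all $E\in I'$. Mollifying an $m_0$-Lipschitz function $w$ gives a smooth $v$ with $|v-w|\leq1$ and $|\nabla v|+|\Delta v|\leq Cm_0$. Let $\psi\in\mathcal{D}(\Lambda_{L_0}(x))$ and $g:=\e^v\psi$. We have:
\begin{equation*}
\e^v(H_\omega-E)\psi=(H_\omega-E)g+\big(2i\nabla v\cdot\pi_\omega+\Delta v-\nabla v\cdot\nabla v\big)g ,
\end{equation*}
and $\|\pi_\omega g\|\leq C(\|g\|+\|(H_\omega-E)g\|)$. Therefore:
\begin{equation*}
\|\e^v(H_\omega-E)\psi\|\geq(1-Cm_0)\|(H_\omega-E)g\|-Cm_0\|g\|\geq\tfrac14L_0^{-1/4}\|g\| .
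\end{equation*}
So the cube is $(m_0,E)$-good for all $E\in I'$, and \eqref{initial} gives the claim.

Now suppose that $p_k,q_k\leq L_k^{-p}$, and put $\ell:=L_k$, $L:=L_{k+1}$. Propositions \ref{step} and \ref{wegner} give $p_{k+1}\leq2\e^{-c\ell^2}\leq\e^{-\ell}$.

Let $|x-y|\geq4L$, and suppose that $\Lambda_L(x)$ and $\Lambda_L(y)$ are both $(m_{k+1},E)$-bad for some $E\in I$. By Proposition \ref{step}, one of two things happens.

In the first case, the grid $\mathcal{G}$ of one of the two cubes has more than $\ell^2$ points which are $(m_k,E)$-bad. Extract $2N$ separated points as in the proof of Proposition \ref{wegner} $i)$, and group them into $N$ pairs. By independence, this case has probability at most $2(L^{2d}q_k)^N\leq2\e^{-c\ell^2}$.

In the second case, $\delta_{\Lambda_L(x)}(\omega,E)$ and $\delta_{\Lambda_L(y)}(\omega,E)$ are both less than $\e^{-L^{1/4}}$. The Dirichlet restriction of $H_\omega$ to $\Lambda_L(x)$ then has an eigenvalue $\lambda$ with $|\lambda-E|<\e^{-L^{1/4}}$. Thus $\lambda\in I'$ and $\delta_{\Lambda_L(y)}(\omega,\lambda)<2\e^{-L^{1/4}}$. By the diamagnetic bound on the heat kernel, there are at most $CL^d$ Dirichlet eigenvalues in $I'$. They are independent of the function $\delta_{\Lambda_L(y)}(\omega,\cdot)$. By Proposition \ref{wegner} $ii)$, this case has probability at most $CL^d\e^{-c\ell^2}$.

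Hence $q_{k+1}\leq\e^{-\ell}$. Since $\e^{-\ell}\leq L^{-p}$, the induction continues.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\subsection{Proof of Theorem \ref{thm3}}
We deduce localization from Proposition \ref{msa} by a variant of the arguments of \cite{DK,GK}. Constants may now depend on $L_0$. If $L=L_k$ and $\Lambda_L(x)$ is $(m_k,E)$-good, Lemma \ref{local} gives, for $\psi$ in the domain of $H_\omega$:
\begin{equation}\label{decay}
\|\psi\|_{C_L(x)}\leq C\e^{\sqrt L}\big(\|(H_\omega-E)\psi\|+\e^{-\bar mL/2}\|\psi\|_{\Lambda_L(x)}\big).
\end{equation}

\subsubsection{Proof of (L2)}
It is enough to consider $4L_k\leq|x-y|<4L_{k+1}$ with $k\geq1$. Put $L:=L_k$. Outside an event of probability at most $q_k$, the interval $I$ is a disjoint union of Borel sets $I_x$ and $I_y$, such that $\Lambda_L(x)$ is good at all energies of $I_x$ and $\Lambda_L(y)$ at all energies of $I_y$.

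Split $I_x$ into at most $C\e^{\bar mL/2}$ non-empty Borel sets $J$ of diameter at most $\e^{-\bar mL/2}$. Applying \eqref{decay} at a point of $J$, we get $\|\chi_x\one_J(H_\omega)\|\leq C\e^{\sqrt L-\bar mL/2}$. Hence:
\begin{equation*}
\|\chi_x\one_{I_x}(H_\omega)\|^2\leq\sum_J\|\chi_x\one_J(H_\omega)\chi_x\|\leq C\e^{2\sqrt L-\bar mL/2}.
\end{equation*}
The same holds for $y$. The norm in (L2) is always at most $1$, and outside the exceptional event it is at most $\|\chi_x\one_{I_x}(H_\omega)\|+\|\chi_y\one_{I_y}(H_\omega)\|$. The expectation is thus bounded by $q_k+C\e^{-cL_k}\leq C\e^{-L_{k-1}}$. Since $L_{k-1}\geq(|x-y|/4)^{1/\alpha^2}$, (L2) holds for any $\zeta<\alpha^{-2}$.

\subsubsection{Proof of (L1)}
By (L2), almost surely $\sum_x\sup_t\|\chi_x\e^{-itH_\omega}\one_I(H_\omega)\chi_y\|<\infty$ for all $y\in\Z^d$. So the orbit of any vector $\one_I(H_\omega)\chi_yf$ stays in a bounded region, up to an arbitrarily small error uniform in time. By the RAGE theorem \cite[Sect.~5.4]{CFKS}, such a vector lies in the pure point subspace. These vectors are total in $\Ran\one_I(H_\omega)$, so the spectrum in $I$ is pure point.

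By Proposition \ref{msa} and the Borel--Cantelli lemma, the following holds almost surely for all large $k$: for every $E\in I$ and every $y\in\Z^d$ with $4L_k\leq|y|\leq4L_{k+1}^2$, one of the cubes $\Lambda_{L_k}(0)$, $\Lambda_{L_k}(y)$ is $(m_k,E)$-good.

Let $H_\omega\psi=E\psi$ with $E\in I$ and $\|\psi\|=1$. Since $\|\psi\|_{C_{L_k}(0)}\to1$, \eqref{decay} forces $\Lambda_{L_k}(0)$ to be $(m_k,E)$-bad for all large $k$. All the above cubes $\Lambda_{L_k}(y)$ are therefore good. For such $y$ in $\frac{L_k}2\Z^d$, \eqref{decay} gives:
\begin{equation*}
\|\psi\|_{C_{L_k}(y)}\leq\e^{-\bar mL_k/4}\max\big\{\|\psi\|_{C_{L_k}(y')}:\ y'\in\tfrac{L_k}2\Z^d,\ |y'-y|\leq L_k\big\}.
\end{equation*}
If $\frac12L_k^2\leq|y|\leq2L_{k+1}^2$, this can be iterated $\lfloor|y|/(2L_k)\rfloor$ times, whence $\|\psi\|_{C_{L_k}(y)}\leq\e^{-\bar m|y|/10}$. As $k$ varies these cells cover the complement of a bounded set, and (L1) follows.

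\subsubsection{Absence of isolated points}
Fix $E\in I$. Since $\sum_kp_k<\infty$, almost surely $\Lambda_{L_k}(0)$ is $(m_k,E)$-good for all large $k$. We have just seen that $E$ is then not an eigenvalue. An isolated point of $\Sigma$ would almost surely be an eigenvalue, so $E$ is not such a point. \qed

\subsection{Proof of Theorem \ref{thm1}}
Constants may now depend on $\nu$. Let $\varphi_0$ be the positive periodic solution of $(-\Delta+V)\varphi_0=E_0\varphi_0$. It is $C^1$ and bounded away from zero. For $\psi\in\mathcal{D}(\Lambda_L(0))$ and $f:=\psi/\varphi_0$, an integration by parts gives:
\begin{equation}\label{gsr}
\langle\psi,(H_\omega-E_0)\psi\rangle=\|\varphi_0\,\pi_\omega f\|^2\geq c\|\pi_\omega f\|^2 .
\end{equation}
Thus $\Sigma\subset[E_0,\infty)$, and the configuration $\omega=0$ shows that $E_0\in\Sigma$. By Theorem \ref{thm3} it remains to check \eqref{initial} for large $L_0$. This is a weak form of the Lifshitz bound of \cite{Na}, and we include the short proof.

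For $j\in\Z^d$, let $\mu_j$ be the lowest eigenvalue of the form $\|\pi_\omega f\|^2_{\Lambda_{r_0}(j)}$ on $H^1(\Lambda_{r_0}(j))$. If $\mu_j=0$, a minimizer satisfies $\nabla f=iA_\omega f$ and has constant modulus, so $B_\omega$ vanishes on $\Lambda_{r_0}(j)$. Once the other amplitudes are fixed, this happens for at most one value of $\omega_j$. Since $\nu$ has no atoms, $\mu_j>0$ almost surely. Hence there is $\mu>0$ with $\PP(\mu_j\geq\mu)\geq\frac12$.

Cover $\Lambda_L(0)$ by at most $CL^d$ disjoint cubes $K$ of side $\varrho:=\lceil\ln L\rceil$. Each of them contains at least $c\varrho^d$ cubes $\Lambda_{r_0}(j)$ with independent $\mu_j$. So every $K$ contains a cube $\Lambda_{r_0}(j)$ with $\mu_j\geq\mu$, except with probability at most $CL^d2^{-c\varrho^d}$. Since $d\geq2$, this is less than $L^{-p}$ for large $L$.

Outside this event, apply the Poincar\'e inequality to $|f|$ on $K$, and then the diamagnetic inequality:
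\begin{equation*}
\|f\|_K^2\leq C\varrho^d\|f\|^2_{\Lambda_{r_0}(j)}+C\varrho^{d+2}\big\|\nabla|f|\big\|_K^2\leq C\varrho^{d+2}\|\pi_\omega f\|_K^2 .
\end{equation*}
Summing over $K$ and using \eqref{gsr}, we get $\delta_{\Lambda_L(0)}(\omega,E_0)\geq c\varrho^{-d-2}\geq L^{-1/4}$ for large $L$. \qed

\subsection{Proof of Theorem \ref{thm2}}
We need a qualitative uncertainty principle, proved in Section 6.2. For an integer $\varrho\geq1$, call a set $O\subset\Z^2$ \emph{$\varrho$-dense} if it meets each square $\varrho k+[0,\varrho)^2$, $k\in\Z^2$.

\begin{lemma}\label{ucp}
Let $d=2$, $u\geq0$, $E_0\in\R$ and $\varrho\geq1$. There is $c_\varrho>0$ such that for all $\omega\in\Omega$, all $\varrho$-dense sets $O$ and all compactly supported $\psi\in H^2(\R^2)$:
\begin{equation*}
\|(H_\omega-E_0)\psi\|^2+\langle\psi,W_O\psi\rangle\geq c_\varrho\|\psi\|^2,\qquad W_O:=\sum_{j\in O}u(\cdot-j).
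\end{equation*}
\end{lemma}

\subsubsection{Location of the spectrum}
Let $\omega\in[0,1]^{\Z^2}$, so that $B_-\leq B_\omega\leq B_+$. We use the supersymmetry of the Pauli operator \cite[Chap.~6]{CFKS}. If $D$ is the closure of $\pi_{\omega,1}+i\pi_{\omega,2}$, then:
\begin{equation*}
\mathfrak{h}:=D^*D=H_\omega-B_\omega,\qquad DD^*=\mathfrak{h}+2B_\omega,
\end{equation*}
and these operators have the same non-zero spectrum. Hence every $\lambda>0$ in $\sigma(\mathfrak{h})$ belongs to $\sigma(\mathfrak{h})+[2B_-,2B_+]$. Iterating until the point $0$ is reached, we obtain:
\begin{equation}\label{pauli}
\sigma(\mathfrak{h})\subset\bigcup_{n\geq0}[2nB_-,2nB_+].
\end{equation}
Since $H_\omega=\mathfrak{h}+B_\omega$, \eqref{bands} follows. In case $i)$ the configuration $\omega\equiv0$, and in case $ii)$ the configuration $\omega\equiv1$, gives a Landau Hamiltonian having $E_0$ in its spectrum. So $E_0\in\Sigma$, and again only \eqref{initial} remains to be checked.

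\subsubsection{The initial estimate}
Define an operator $X$, a function $b\geq0$ and a number $g>0$ as follows:
\begin{align*}
i)&\quad X:=\mathfrak{h}-2nB_-,\quad b:=B_\omega-B_-,\quad g:=(2n+1)B_--(2n-1)B_+,\\
ii)&\quad X:=2nB_+-\mathfrak{h},\quad b:=B_+-B_\omega,\quad g:=(2n+3)B_--(2n+1)B_+ .
\end{align*}
In both cases $X+b=\pm(H_\omega-E_0)$ and $b\leq B_+-B_-$. By \eqref{pauli}, the negative spectrum of $X$, if there is any, lies in $(-\infty,-g-(B_+-B_-)]$.

Let $\psi\in\mathcal{D}(\Lambda_L(0))$ be a unit vector and $\eta:=\|(H_\omega-E_0)\psi\|$. Write $\psi=\psi_++\psi_-$ with $\psi_+:=\one_{[0,\infty)}(X)\psi$. Then:
\begin{align*}
\eta&\geq\Re\langle\psi_+-\psi_-,(X+b)\psi\rangle\\
&=\langle\psi_+,(X+b)\psi_+\rangle-\langle\psi_-,(X+b)\psi_-\rangle
\geq\langle\psi_+,b\psi_+\rangle+g\|\psi_-\|^2 .
\end{align*}
Consequently:
\begin{equation}\label{bsmall}
\langle\psi,b\psi\rangle\leq2\langle\psi_+,b\psi_+\rangle+2\|b\|_\infty\|\psi_-\|^2\leq C\eta .
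\end{equation}

We have $b=\sum_j\tilde\omega_ju(\cdot-j)$, with $\tilde\omega_j=\omega_j$ in case $i)$ and $\tilde\omega_j=1-\omega_j$ in case $ii)$. Let $O$ consist of the sites outside $\Lambda_{2L}(0)$ and of those with $\tilde\omega_j\geq L^{-1/8}$. Then $b\geq L^{-1/8}W_O$ on $\Lambda_L(0)$.

Fix $\varrho$ with $\theta\varrho^2\geq8(p+3)$. By (R2), the probability that $O$ is not $\varrho$-dense is at most $CL^2(c_\nu L^{-\theta/8})^{\varrho^2}$, which is less than $L^{-p}$ for large $L$. If $O$ is $\varrho$-dense, Lemma \ref{ucp} and \eqref{bsmall} give:
\begin{equation*}
c_\varrho\leq\eta^2+CL^{1/8}\eta .
\end{equation*}
Hence $\eta\geq L^{-1/4}$ for large $L$, and \eqref{initial} holds. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{cartan}}
We use a classical lemma of Landau \cite[Sect.~3.9, Lemma $\alpha$]{Ti}. Let $g$ be holomorphic near the disc $|\zeta-\zeta_0|\leq20$, with $|g|<\e^K|g(\zeta_0)|$ on this disc and $K>1$. Then, with an absolute constant $C$:
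\begin{equation}\label{landau}
\Big|\frac{g'(\zeta)}{g(\zeta)}-\sum_i\frac1{\zeta-\zeta_i}\Big|\leq CK\qquad\text{for }|\zeta-\zeta_0|\leq5 .
\end{equation}
The sum runs over the zeros with $|\zeta_i-\zeta_0|\leq10$. By Jensen's formula there are at most $K/\ln2$ of them.

Fix $z\in[-2,2]^k$. The function $\zeta\mapsto F(z-\zeta z)$ is bounded by $1$ on $|\zeta|<14$, so its $i$-th Taylor coefficient has modulus at most $14^{-i}$. At $\zeta=1$ it has modulus at least $\e^{-M}$. Hence some coefficient of order $i\leq M$ has modulus at least $\e^{-M}/(2M+2)$. This coefficient is bounded by $(2M)^i\max_{|\beta|=i}|\partial^\beta F(z)|$, where $|\beta|$ is the order of the derivative. For large $M$ we thus find a chain
\begin{equation*}
g_0=F,\quad g_1=\partial_{j_1}g_0,\quad\dots,\quad g_i=\partial_{j_i}g_{i-1},\qquad|g_i(z)|\geq\e^{-M^2}.
\end{equation*}

Suppose that $|F(z)|\leq\e^{-M^4}$. Then $|g_l(z)|<\e^{-M^2}|g_{l+1}(z)|$ for some $l<i$, since otherwise $|F(z)|\geq\e^{-M^2(M+1)}$. Take the largest such $l$, and put $g:=g_l$, $j:=j_{l+1}$. We obtain:
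\begin{equation}\label{steep}
|g(z)|<\e^{-M^2}|\partial_jg(z)|,\qquad|\partial_jg(z)|\geq\e^{-M^4}.
\end{equation}
There are at most $M^{M+1}$ possible pairs $(g,j)$.

Fix such a pair, freeze all the variables except $z_j$, and regard $g$ as a function of $z_j$. By Cauchy's estimates, $|g|\leq M!$ for $|z_j|\leq25$. If \eqref{steep} holds at some point of $[-2,2]$, Cauchy's estimates also provide $\zeta_0$ with $|\zeta_0|\leq3$ and $|g(\zeta_0)|\geq\e^{-M^4}$. Then \eqref{landau} holds on $[-2,2]$ with $K=2M^4$. It shows that every $z_j\in[-2,2]$ satisfying \eqref{steep} lies within $CM^4\e^{-M^2}$ of one of at most $CM^4$ zeros.

By the H\"older bound and Fubini's theorem:
\begin{equation*}
\PP\big(|F(z)|\leq\e^{-M^4}\big)\leq M^{M+1}\cdot CM^4\big(CM^4\e^{-M^2}\big)^\theta\leq\e^{-M}
\end{equation*}
for large $M$. \qed

\subsection{Proof of Lemma \ref{ucp}}
Suppose that the lemma fails. Then there are $\varepsilon_k\downarrow0$, configurations $\omega^{k}$, $\varrho$-dense sets $O_k$ and functions $\psi_k\neq0$ such that:
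\begin{equation*}
\int_{\R^2}e_k\leq\varepsilon_k\|\psi_k\|^2,\qquad e_k:=|(H_{\omega^k}-E_0)\psi_k|^2+W_{O_k}|\psi_k|^2 .
\end{equation*}
For a square $K$ of the tiling of side $\varrho$, let $K'$ be its open $(r_0+1)$-neighborhood. The sets $K'$ overlap at most $N=N(\varrho,r_0)$ times. Summing over the tiling, we see that for each $k$ there is a square $K$ with $\|\psi_k\|_K>0$ and:
\begin{equation*}
\varepsilon_k^{-1}\int_{K'}e_k+\|\psi_k\|^2_{K'}\leq2N\|\psi_k\|_K^2 .
\end{equation*}
After a lattice translation, a gauge transformation and a normalization, we may assume that $K=[0,\varrho)^2$ and $\|\psi_k\|_K=1$.

Along a subsequence, $\omega^k$ converges to some $\omega\in\Omega$, so that $A_{\omega^k}\to A_\omega$ in $C^1(\overline{K'})$. We may also assume that one site $j\in K$ belongs to all the $O_k$. By interior elliptic estimates, $(\psi_k)$ is bounded in $H^2_{\mathrm{loc}}(K')$. A further subsequence converges in $H^1_{\mathrm{loc}}(K')$ to some $\psi\in H^2_{\mathrm{loc}}(K')$. This limit satisfies $\|\psi\|_K=1$ and $(H_\omega-E_0)\psi=0$ in $K'$. It vanishes on the non-empty open set $\{u(\cdot-j)>0\}\subset K'$.

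By the unique continuation theorem \cite{Ar}, an $H^2_{\mathrm{loc}}$ solution of $|\Delta\psi|\leq C(|\psi|+|\nabla\psi|)$ in a connected open set is zero as soon as it vanishes on a non-empty open subset. This contradicts $\|\psi\|_K=1$. \qed

\end{document}
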